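\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\pP}{\mathbb P}
\newcommand{\KK}{\mathcal K}
\newcommand{\HH}{\mathcal H}
\newcommand{\VV}{\mathcal V}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\PN}{\mathsf P}
\newcommand{\QN}{\mathsf Q}
\newcommand{\El}{\mathsf E}
\newcommand{\bH}{\mathbf H}
\newcommand{\bS}{\mathbf S}
\newcommand{\bL}{\mathbf L}
\newcommand{\bF}{\mathbf F}
\newcommand{\bY}{\mathbf Y}
\newcommand{\by}{\mathbf y}
\newcommand{\bD}{\mathbf\Delta}
\newcommand{\lag}{\langle}
\newcommand{\rag}{\rangle}
\newcommand{\la}{\lambda}
\newcommand{\es}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Gr}{\mathrm{Gr}}
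\newcommand{\Ext}{{\textstyle\bigwedge}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Simplicity of the Lyapunov spectrum and unique ergodicity of the projective process for the stochastic 2D Navier--Stokes system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider two linear equations driven by the white-forced Navier--Stokes flow on the two-dimensional torus: the equation of a passive scalar and the linearised Navier--Stokes system. The noise acts on every Fourier mode, but its amplitudes may decay arbitrarily fast. We prove that every finite Lyapunov exponent is simple. When the top exponent is finite, it is attained almost surely from every non-zero initial state, any two solutions become asymptotically proportional, and the projective process has a unique stationary measure. For the passive scalar, all the exponents are shown to be finite for every diffusivity outside a set of Hausdorff dimension zero. The proof extends the mechanism of the refined uniform Feller property to operator-valued functionals and combines it with the invariance principle and a Lie algebra computation.
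\end{abstract}

\setcounter{section}{-1}

\section{Introduction}

Let $w(t)$ be the vorticity of a randomly forced incompressible fluid on the torus $\T^2=\R^2/2\pi\Z^2$:
\begin{equation}\label{E:0.1}
\p_t w+\KK w\cdot\nabla w=\nu\Delta w+\eta .
\end{equation}
Here $\nu>0$, $\KK=\nabla^\perp\Delta^{-1}$ is the Biot--Savart operator, and $\eta$ is white in time. This paper is concerned with the linear equation
\begin{equation}\label{E:0.2}
\p_t\theta=\kappa\Delta\theta+L_{w(t)}\theta,\qquad L_w\theta=-\KK w\cdot\nabla\theta-\iota\,\KK\theta\cdot\nabla w,
\end{equation}
where $\kappa>0$ and $\iota\in\{0,1\}$. For $\iota=0$, it describes a {\it passive scalar} carried by the fluid. For $\iota=1$ and $\kappa=\nu$, it is the {\it linearised Navier--Stokes system}.

\smallskip
The multiplicative ergodic theorem \cite{Ru,LL} associates with \eqref{E:0.2} a sequence of Lyapunov exponents $\la_1\ge\la_2\ge\dots\ge-\infty$. It does not say whether they are distinct, or whether a prescribed initial state grows at the rate $\la_1$. Nor does it say whether the {\it projective process}, formed by $w(t)$ and the line spanned by $\theta(t)$, forgets its initial state. For the passive scalar, the last question asks whether solutions settle on a single random pattern, the ``strange eigenmode'' seen numerically by Pierrehumbert~\cite{Pi}.

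\smallskip
For products of random matrices, these questions are answered in \cite{GR,GM}. For Galerkin truncations of \eqref{E:0.1}, Bedrossian and Punshon-Smith \cite{BPS} verified the H\"ormander condition for the projective process. Much less is known for PDEs. If the equation preserves positivity and the solutions are positive, one can use a Doeblin-type argument (e.g., see \cite{GK}). This does not apply to \eqref{E:0.2}, whose solutions have zero mean. Hairer and Rosati \cite{HR} constructed a Lyapunov function for the projective process of linear SPDEs with white-in-time coefficients, and obtained uniqueness of the stationary measure under a strong non-degeneracy assumption. The work closest to ours is that of Hairer, Punshon-Smith, Rosati, and Yoo \cite{HPRY}. For both versions of \eqref{E:0.2} and a non-degenerate noise with power-law spectrum, they proved a drift condition for the projective process and a finite lower bound for~$\la_1$. The uniqueness of the stationary measure was left open. To our knowledge, that problem and the simplicity of the exponents have remained unsolved.

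\smallskip
We solve both problems for any noise that acts on all the Fourier modes. The first result states that every finite exponent is simple. The second shows that, if $\la_1$ is finite, then the projective process is uniquely ergodic and every non-zero initial state grows at the rate $\la_1$. It has a version for subspaces of any finite dimension. The third result concerns the passive scalar: all the exponents are finite, unless $\kappa$ belongs to a set of Hausdorff dimension zero.

\smallskip
Our starting point is the {\it refined uniform Feller property} of Martirosyan and Nersesyan \cite[Proposition~4.1]{MN}, which develops the approach of \cite{KS00,JNPS}. They couple two trajectories so that the first $N$ modes agree. The other modes are then squeezed at a rate that grows with $N$. For large $N$, this rate exceeds the growth rate of any given Feynman--Kac weight, and the remaining error is as small as one wishes. We apply this idea with the solution operator of \eqref{E:0.2} in place of the scalar weight. It allows us to modify $w$ on a finite time interval by an almost arbitrary small function $\es\varphi$, while changing the law of $w$ only slightly and leaving the remote future essentially intact. We can therefore differentiate, with respect to $\varphi$, objects that depend on the entire future, such as the space of slowly growing solutions.

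This has two consequences. First, if a given vector grows slowly with positive probability, then so do all its derivatives with respect to $\varphi$. A bootstrap argument and a computation with Fourier modes show that this is impossible. Second, a multiple exponent gives rise to a probability measure on a projective space that is preserved by all these modifications. Differentiating, we obtain an algebraic relation which is excluded by the first consequence.

\smallskip
Several other ingredients are borrowed. Imposing the low modes by a Girsanov shift goes back to \cite{EMS}. The vanishing of the derivative on a level set is the locality principle of Malliavin calculus \cite{BH}. The use of Ledrappier's invariance principle \cite{Le} together with holonomies follows \cite{BGV,AV}. Lemma~\ref{L:2.1} is a form of Ruelle's perturbation theorem \cite{Ru}. The idea of extracting elementary matrices from commutators of Fourier modes appears in \cite{BPS}. The finiteness of the exponents is obtained by Herman's subharmonicity method~\cite{He}.

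\smallskip
Section~\ref{S:1} contains the statements. Section~\ref{S:2} collects what is needed about the linear equation, including an algebraic criterion. The theorems are proved in Section~\ref{S:3} with the help of a coupling, which is constructed independently in Section~\ref{S:4}. Two applications are given in Section~\ref{S:5}.

\subsection*{Notation}

$H$ is the space of real functions in $L^2(\T^2)$ with zero mean, with scalar product $\lag\cdot,\cdot\rag$ and norm $\|\cdot\|$. The scalar product is extended bilinearly to complex functions. $H^s$ is the Sobolev space with the norm $\|\theta\|_s=\|(-\Delta)^{s/2}\theta\|$.

\smallskip\noindent
$e_k(x)=e^{ik\cdot x}$ for $k\in\Z^2\setminus\{0\}$, and $\{f_j\}$ is the orthonormal basis of $H$ formed by sines and cosines.

\smallskip\noindent
$\PN_N$ is the orthogonal projection onto the modes $|k|\le N$, and $\QN_N=I-\PN_N$.

\smallskip\noindent
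$\Gr_r$ is the set of $r$-dimensional subspaces of $H$. The distance $d$ between two subspaces is the norm of the difference of their orthogonal projections.

\smallskip\noindent
$\Ext^rH$ is the $r^{\rm th}$ exterior power, with $\lag\theta_1\wedge\dots\wedge\theta_r,y_1\wedge\dots\wedge y_r\rag=\det\lag\theta_i,y_j\rag$, and $\Ext^0H=\R$.

\section{Main results}\label{S:1}

We make one assumption on the noise.

\medskip\noindent
{\bf (A)} {\sl The force has the form $\eta=\p_t\sum_j b_j\beta_j(t)f_j$, where $\beta_j$ are independent standard Brownian motions, $b_j\ne0$ for all $j$, and $\sum_jb_j^2<\infty$.}

\medskip
Let us recall some standard facts (see Chapters~2 and~3 of \cite{KS}). For any $w_0\in H$, equation \eqref{E:0.1} has a unique solution in $C(\R_+;H)\cap L^2_{\rm loc}(\R_+;H^1)$. We denote its law by $\pP_{w_0}$. The solutions form a Markov family with a unique stationary measure $\mu$, which has finite moments of all orders and attracts the transition probabilities. Consequently, the shifts $\vartheta_t$ form a mixing flow on the space $\Omega=C(\R;H)$ endowed with the law $\pP$ of the stationary solution. We write $\FF_t$ for the $\sigma$-algebra generated by $w(s)$, $s\le t$.

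The It\^o formula for $\|w\|^4$ and the law of large numbers for martingales give a number $M_0$ such that, for any $w_0\in H$,
\begin{equation}\label{E:1.1}
\sup_{t\ge0}\Bigl(\int_0^t\|w(s)\|^4\dd s-M_0t\Bigr)<\infty\qquad\text{$\pP_{w_0}$-almost surely.}
\end{equation}
A path with this property will be called {\it tame}.

\smallskip
Let $S_{s,t}=S^w_{s,t}:H\to H$ be the solution operator of \eqref{E:0.2}, and let $S_t=S_{0,t}$. The Lyapunov exponents are the non-random numbers defined by
$$
\la_1+\dots+\la_r=\lim_{t\to\infty}\frac1t\log\|\Ext^rS_t\|\qquad\text{$\pP$-almost surely},
$$
with $\la_r=-\infty$ if the limit is $-\infty$. In the first two theorems, $\nu,\kappa>0$ and $\iota\in\{0,1\}$ are arbitrary.

\begin{theorem}\label{T:1.1}
Under Condition {\rm(A)}, every finite Lyapunov exponent is simple: if $\la_r>-\infty$, then $\la_r>\la_{r+1}$.
\end{theorem}

In particular, the non-negative exponents of the stochastic Navier--Stokes system are pairwise distinct, and at most one of them is zero.

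The operators $S_t$ are injective, so $(w(t),S_t\VV)$ is a Markov process in $H\times\Gr_r$. For $r=1$, it is the projective process.

\begin{theorem}\label{T:1.2}
Let Condition {\rm(A)} hold and let $\la_r>-\infty$. Then the following assertions are true for any $w_0\in H$ and $\VV,\VV'\in\Gr_r$.
\begin{description}
\item[Growth.] If $\theta_1,\dots,\theta_r$ is a basis of $\VV$, then, $\pP_{w_0}$-almost surely,
$$
\lim_{t\to\infty}\frac1t\log\|S_t\theta_1\wedge\dots\wedge S_t\theta_r\|=\la_1+\dots+\la_r .
$$
\item[Synchronisation.] We have, $\pP_{w_0}$-almost surely,
$$
\limsup_{t\to\infty}\frac1t\log d(S_t\VV,S_t\VV')\le\la_{r+1}-\la_r<0 .
$$
\item[Unique ergodicity.] The process $(w(t),S_t\VV)$ has a unique stationary measure $\mu_r$, and its law converges weakly to $\mu_r$ as $t\to\infty$.
\end{description}
\end{theorem}

In the setting of \cite{HPRY}, the hypothesis $\la_1>-\infty$ is the main result of that paper, so Theorem~\ref{T:1.2} applies there with $r=1$. For the passive scalar, we can check the hypothesis for every $r$ and any decay of the amplitudes~$b_j$.

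\begin{theorem}\label{T:1.3}
Let Condition {\rm(A)} hold and let $\iota=0$. There is a set $\mathcal N\subset(0,\infty)$ of Hausdorff dimension zero such that, for $\kappa\notin\mathcal N$, all the exponents are finite. For these $\kappa$, we thus have $\la_1>\la_2>\la_3>\dots$
\end{theorem}

We do not prove that $\mathcal N$ is empty, or that the lower exponents are finite when $\iota=1$. We also do not treat a noise acting on finitely many modes.

\section{Linear cocycles and an algebraic criterion}\label{S:2}

Throughout the paper, $\bH$ is one of the spaces $\Ext^rH$ or $\Ext^aH\otimes\Ext^bH$, regarded as a closed subspace of a tensor power $H^{\otimes n}$. We write $\bS_{s,t}$ for the restriction of $S_{s,t}^{\otimes n}$ to $\bH$. For $X=\Delta$, $L_w$, etc., the bold letter $\mathbf X$ denotes the sum of $n$ copies of $X$, each acting on one factor. Thus $\bS_{s,t}$ is the solution operator of $\p_t\Theta=\kappa\bD\Theta+\bL_w\Theta$. The spaces $\bH^s$ and their norms are defined by means of $\bD$.

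\subsection{A priori estimates}

Integrating by parts and using the embeddings $H^{1/2}\subset L^4$ and $H^{3/2}\subset L^\infty$, we see that $L_w:H^{1/2}\to H^{-1}$ has norm at most $C\|w\|$. Hence
\begin{equation}\label{E:2.1}
|\lag\bL_w\Theta,\Xi\rag|\le C\|w\|\,\|\Theta\|_{1/2}\|\Xi\|_1 .
\end{equation}
If $v$ is a trigonometric polynomial, then $\bL_v$ and $\bL_v^*$ are bounded from $\bH^1$ to~$\bH$.

For any continuous path $w$, real or complex, \eqref{E:2.1} and the energy method give
\begin{equation}\label{E:2.2}
\sup_{[s,t]}\|\Theta\|^2+\int_s^t\|\Theta\|_1^2\dd\tau\le C\exp\Bigl(C\int_s^t\|w\|^4\dd\tau\Bigr)\|\Theta(s)\|^2 .
\end{equation}
An {\it adjoint solution} is a function $\Xi$ such that $\Xi(s)=\bS_{s,t}^*\Xi(t)$ for $s\le t$. It satisfies \eqref{E:2.2} with $\|\Xi(t)\|$ in place of $\|\Theta(s)\|$. If $\Theta'$ is a solution for a path $w'$ and $\Xi$ is an adjoint solution for $w$, then
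\begin{equation}\label{E:2.3}
\lag\Theta'(t),\Xi(t)\rag=\lag\Theta'(s),\Xi(s)\rag+\int_s^t\lag\bL_{w'-w}\Theta',\Xi\rag\dd\tau .
\end{equation}
Together with \eqref{E:2.1} and \eqref{E:2.2}, this yields
\begin{equation}\label{E:2.4}
\|\bS^{w'}_{s,t}-\bS^w_{s,t}\|\le C\exp\Bigl(C\int_s^t(\|w\|^4+\|w'\|^4)\dd\tau\Bigr)\sup_{[s,t]}\|w'-w\| .
\end{equation}
For $v\in C([0,1];\PN_NH)$, the function $z\mapsto\bS^{w+zv}_{0,t}\Theta$ is entire. Its Taylor coefficients belong to $C([0,1];\bH)\cap L^2(0,1;\bH^1)$ and are given by
\begin{equation}\label{E:2.5}
\Theta^{(0)}(t)=\bS^w_{0,t}\Theta,\qquad\Theta^{(j+1)}(t)=\int_0^t\bS^w_{s,t}\bL_{v(s)}\Theta^{(j)}(s)\dd s .
\end{equation}

For $s<t$, the operator $S_{s,t}$ is compact, by \eqref{E:2.2} and the Aubin--Lions lemma. Moreover, $\|L_w\theta\|+\|L_w^*\theta\|\le C\|w\|_1\|\theta\|_1$. The backward uniqueness theorem \cite{BT} therefore shows that $S_{s,t}$ and $S^*_{s,t}$ are injective if $w\in L^2(s,t;H^1)$.

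Two paths will be called {\it $K$-close}, where $K\ge1$, if $\sup_{t\ge0}e^{Kt}\|w'(t)-w(t)\|<\infty$. If one of them is tame, then the exponential factors in \eqref{E:2.2} and \eqref{E:2.4}, for either path and $0\le s\le t$, are bounded by $Ce^{Mt}$. The constant $C$ depends on the paths, but {\it $M$ depends only on $n$, $\kappa$, and $M_0$}.

\subsection{The Oseledets splitting and its perturbations}\label{S:2.2}

We use the multiplicative ergodic theorem for injective compact cocycles \cite{Ru,LL} in the following form. Every finite exponent has finite multiplicity. Call $r\ge1$ a {\it gap index} if $\la_r>\la_{r+1}$, and call $0$ a gap index too. For each gap index, there is $\pP$-almost surely an invariant splitting $H=F_r\oplus V_r$ with $\dim F_r=r$. The exponents on $F_r$ are $\la_1,\dots,\la_r$, and $V_r$ consists of the vectors whose growth rate is at most $\la_{r+1}$. The space $F_r$ is determined by the backward solutions, so it is $\FF_0$-measurable. We set $Y_r=V_r^\perp$.

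The theorem also applies to $\bS$. Suppose its top exponent $\Lambda$ is finite, and let $\Lambda'<\Lambda$ be any real number not smaller than the next exponent. Let $\Pi(t)$ be the Oseledets projection onto the top space $\bF(t)$ at time $t$. Then $\Pi(t)\bS_{s,t}=\bS_{s,t}\Pi(s)$, and $\bS_{s,t}:\bF(s)\to\bF(t)$ has an inverse, denoted by $\bS_{s,t}^{-1}$. Almost surely, for any $\delta>0$ and $0\le s\le t$, we have the tempered estimates
\begin{equation}\label{E:2.6}
\begin{gathered}
\|\bS_{s,t}(I-\Pi(s))\|\le C_\delta e^{\delta t+\Lambda'(t-s)},\\
\|\bS_{s,t}\Pi(s)\|\le C_\delta e^{\delta t+\Lambda(t-s)},\qquad
\|\bS_{s,t}^{-1}\Pi(t)\|\le C_\delta e^{\delta t-\Lambda(t-s)} .
\end{gathered}
\end{equation}
Let $\bY(t)$ be the range of $\Pi(t)^*$. Any non-zero $\Xi_0\in\bY(0)$ generates an adjoint solution $\Xi(t)=(\bS_{0,t}^{-1}\Pi(t))^*\Xi_0\in\bY(t)$, which we call {\it principal}. By \eqref{E:2.6}, it satisfies $\|\Xi(t)\|=e^{(-\Lambda+o(1))t}$.

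We shall need two cases. In both, $a<b$ are gap indices.
\begin{description}
\item[(i)] $\bH=\Ext^aH\otimes\Ext^bH$. Then $\Lambda$ is simple and $\bY=\Ext^aY_a\otimes\Ext^bY_b$. This line is spanned by a {\it flag tensor}, that is, a tensor of the form
$$
(y_1\wedge\dots\wedge y_a)\otimes(y_1\wedge\dots\wedge y_b).
$$
The flag tensors form a closed subset of $\bH$.
\item[(ii)] $\bH=\Ext^{a+1}H$ and $\la_{a+1}=\dots=\la_b$. Then $\Lambda$ has multiplicity $b-a$, and $\bF=(\Ext^aF_a)\wedge F_b$, $\bY=(\Ext^aY_a)\wedge Y_b$.
\end{description}
Let us set $K_0=2M+|\Lambda|+|\Lambda'|+3$.

\begin{lemma}\label{L:2.1}
Let a path $w$ satisfy \eqref{E:2.6}, let $w'$ be $K_0$-close to it, and let one of them be tame. Write $\bS'=\bS^{w'}$. Then there are operators $\HH_s:\bH\to\bF(s)$, $s\ge0$, such that, for any $\delta>0$ and $t\ge s$,
\begin{equation}\label{E:2.7}
\|\HH_s-\Pi(s)\|\le Ce^{-s},\qquad\|\bS'_{s,t}-\bS_{s,t}\HH_s\|\le C_{s,\delta}\,e^{(\Lambda'+\delta)t}.
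\end{equation}
For any principal adjoint solution $\Xi$ associated with $w$, we have
\begin{equation}\label{E:2.8}
\HH_s^*\,\Xi(s)=\lim_{t\to\infty}(\bS'_{s,t})^*\,\Xi(t)\quad\text{in $\bH$}.
\end{equation}
\end{lemma}

\begin{proof}
Let $t_k=s+k$ and $R_k=(\bS'_{t_{k-1},t_k}-\bS_{t_{k-1},t_k})\bS'_{s,t_{k-1}}$. By \eqref{E:2.2} and \eqref{E:2.4},
$$
\|R_k\|\le Ce^{-(|\Lambda|+|\Lambda'|+3)t_k},\qquad
\bS'_{s,t_j}=\bS_{s,t_j}+\sum_{k=1}^j\bS_{t_k,t_j}R_k .
$$
We define $\HH_s=\Pi(s)+\sum_{k\ge1}\bS_{s,t_k}^{-1}\Pi(t_k)R_k$. The first inequality in \eqref{E:2.7} follows from \eqref{E:2.6}. Further, the difference $\bS'_{s,t_j}-\bS_{s,t_j}\HH_s$ is equal to
$$
\bS_{s,t_j}(I-\Pi(s))+\sum_{k\le j}\bS_{t_k,t_j}(I-\Pi(t_k))R_k-\sum_{k>j}\bS_{t_j,t_k}^{-1}\Pi(t_k)R_k .
$$
By \eqref{E:2.6}, each of the three terms is $O(e^{(\Lambda'+\delta)t_j})$. For $t_j<t<t_{j+1}$, we use \eqref{E:2.4} once more, together with the bound $\|\bS_{t_j,t}\|\le Ce^{\delta t}$. Finally, \eqref{E:2.8} follows from \eqref{E:2.7}, since $\|\Xi(t)\|=e^{(-\Lambda+o(1))t}$ and $\Lambda'<\Lambda$.
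\end{proof}

\subsection{An algebraic criterion}

The results of this subsection are deterministic. With $k\times\ell=k_1\ell_2-k_2\ell_1$, the operator $L_k:=L_{e_k}$ acts by
\begin{equation}\label{E:2.9}
L_ke_\ell=-c(k,\ell)\,e_{k+\ell},\qquad c(k,\ell)=(k\times\ell)\bigl(|k|^{-2}-\iota|\ell|^{-2}\bigr).
\end{equation}

\begin{theorem}\label{T:2.2}
Let $0\le a<b$, let $\Theta\in\Ext^aH\otimes\Ext^bH$, and let $\by$ be a non-zero flag tensor. Assume that
\begin{equation}\label{E:2.10}
\lag\bS^v_{0,1}\Theta,\by\rag=0\quad\text{for any $v\in C([0,1];H)$}.
\end{equation}
Then $\Theta$ is orthogonal to all flag tensors.
\end{theorem}

\begin{proof}
{\it Step 1: Separation of frequencies.}
We take $v=\sum_{i=1}^jz_i\chi_i(t)v_i$ in \eqref{E:2.10}, where $v_i$ are trigonometric polynomials and $\chi_i$ are continuous functions with disjoint supports. Let us compute the coefficient of $z_1\cdots z_j$ by \eqref{E:2.5} with $w=0$, and shrink the supports to points. The result is linear in each $v_i$, so we may take $v_i=e_{k_i}$. We get
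\begin{equation}\label{E:2.11}
\bigl\lag e^{\tau_0\kappa\bD}\bL_{k_1}e^{\tau_1\kappa\bD}\cdots\bL_{k_j}e^{\tau_j\kappa\bD}\Theta,\by\bigr\rag=0
\end{equation}
whenever $\tau_i>0$ and $\tau_0+\dots+\tau_j=1$. By analytic continuation, \eqref{E:2.11} holds for complex $\tau_i$ with positive real parts and sum $1$.

Let us choose
$$
\tau_i=(j+1)^{-1}+\sqrt{-1}\,\kappa^{-1}(\sigma_i-\sigma_{i+1}),
$$
where $\sigma_1,\dots,\sigma_j$ are real and $\sigma_0=\sigma_{j+1}=0$. This amounts to taking all $\tau_i$ equal to $(j+1)^{-1}$ and conjugating $L_{k_i}$ by the Schr\"odinger group at time $\sigma_i$. The conjugated operator is $2\pi$-periodic in $\sigma_i$. Its Fourier coefficients are the operators $L_{k_i}^h$, $h\in\Z$, where
$$
L_k^he_\ell=L_ke_\ell\quad\text{if $|\ell+k|^2-|\ell|^2=h$},\qquad L_k^he_\ell=0\quad\text{otherwise}.
$$
We take Fourier coefficients in each $\sigma_i$, and then move the heat operators to the right using $e^{\tau\Delta}L_k^h=e^{-\tau h}L_k^he^{\tau\Delta}$. With $\Theta_1=e^{\kappa\bD}\Theta$, which is smooth, this gives $\lag\bL^{h_1}_{k_1}\cdots\bL^{h_j}_{k_j}\Theta_1,\by\rag=0$.

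Let $\mathfrak g$ be the complex Lie algebra generated by the operators $L_k^h$, acting on smooth functions. The map $X\mapsto\mathbf X$ preserves commutators, so
\begin{equation}\label{E:2.12}
\lag\mathbf X_1\cdots\mathbf X_j\Theta_1,\by\rag=0\quad\text{for any $j\ge0$ and $X_1,\dots,X_j\in\mathfrak g$}.
\end{equation}

\smallskip
{\it Step 2: Elementary matrices.}
Let $\El_{\ell'\ell}$ be the operator that sends $e_\ell$ to $e_{\ell'}$ and annihilates the other modes. We claim that $\El_{\ell'\ell}\in\mathfrak g$ for all non-zero $\ell\ne\ell'$.

Write $\ell=(x,y)$, $\ell'=(x',y')$, $\alpha=x'-x$, and $\beta=y'-y$. Assume for the moment that $\alpha\beta\ne0$ and that $(x',y)$ and $(x,y')$ are non-zero. For suitable $h$ and $h'$, the operator $L^h_{(\alpha,0)}$ acts only on the modes with first coordinate $x$, and $L^{h'}_{(0,\beta)}$ only on those with second coordinate $y$. Each of them preserves the coordinate selected by the other. Hence \eqref{E:2.9} gives
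$$
\bigl[L^{h'}_{(0,\beta)},L^h_{(\alpha,0)}\bigr]=-\alpha\beta\,(T_1-T_2)\,\El_{\ell'\ell},
$$
where
\begin{align*}
T_1&=x'y\Bigl(\frac1{\beta^2}-\frac{\iota}{x'^2+y^2}\Bigr)\Bigl(\frac1{\alpha^2}-\frac{\iota}{x^2+y^2}\Bigr),\\
T_2&=xy'\Bigl(\frac1{\alpha^2}-\frac{\iota}{x^2+y'^2}\Bigr)\Bigl(\frac1{\beta^2}-\frac{\iota}{x^2+y^2}\Bigr).
\end{align*}
Let us check that, when one of the points $\ell,\ell'$ is fixed and non-zero, $T_1-T_2$ is a non-zero rational function of the other one.

For $\iota=0$, this is clear, since $T_1-T_2=(x'y-xy')/(\alpha\beta)^2$. Let $\iota=1$. If the fixed point lies on a coordinate axis, then one of $T_1,T_2$ vanishes identically and the other is a product of non-zero rational functions. If $\ell$ is fixed and $xy\ne0$, then $T_1$ has a pole along the complex line $x'=\sqrt{-1}\,y$, because $\alpha^2$ is not real there. If $\ell'$ is fixed and $x'y'\ne0$, then $T_1$ has a pole along $y=\sqrt{-1}\,x'$. In both cases, $T_2$ is regular at a generic point of that line.

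A non-zero polynomial cannot vanish on all of $\Z^2$. So, given non-zero $\ell\ne\ell''$, we can find a third point $\ell'$ such that $\El_{\ell'\ell}$ and $\El_{\ell''\ell'}$ are both in $\mathfrak g$. Their commutator is $\El_{\ell''\ell}$, and the claim follows.

\smallskip
{\it Step 3: Conclusion.}
For $X=\El_{\ell'\ell}$ with $\ell\ne\ell'$, we have $X^2=0$, so that $(I+zX)^{\otimes n}=\exp(z\mathbf X)$ is a polynomial in $\mathbf X$. The elementary matrices $I+zX$ generate the special linear groups. Thus \eqref{E:2.12} implies that
$$
\lag\Theta_1,g^{\otimes n}\by\rag=0\quad\text{for any $R\ge1$ and $g\in SL(\PN_RH)$},
$$
where $g$ is extended by the identity to $\QN_RH$.

The vectors $y_1,\dots,y_b$ defining $\by$ are linearly independent. Let $z_1,\dots,z_b$ be linearly independent trigonometric polynomials. For large $R$, there is $g\in SL(\PN_RH)$ such that $g\PN_Ry_i=z_i$ for all $i$, and then $gy_i=z_i+\QN_Ry_i$. Letting $R\to\infty$, we see that $\Theta_1$ is orthogonal to the flag tensor built from $z_1,\dots,z_b$. Hence $\Theta$ is orthogonal to the one built from $e^{\kappa\Delta}z_1,\dots,e^{\kappa\Delta}z_b$. Such families are dense in the set of all $b$-tuples of vectors.
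\end{proof}

\begin{lemma}\label{L:2.3}
For any non-zero $\theta\in H^1$, the vectors $L_{f_j}\theta$, $j\ge1$, span an infinite-dimensional space.
\end{lemma}

\begin{proof}
Choose $\ell$ such that the Fourier coefficient $\theta_\ell$ is non-zero, and let $k=m\ell^\perp$, $m\ge2$. By \eqref{E:2.9}, the coefficient of $L_k\theta$ at $k+\ell$ has modulus $|m^{-1}-\iota m|\,|\theta_\ell|$, whereas $\|L_k\theta\|\le C(m^{-1}+\iota m)\|\theta\|_1$. The ratio of these numbers stays away from zero as $m\to\infty$. This cannot happen in a finite-dimensional space, on whose unit sphere the Fourier coefficients tend to zero uniformly.
\end{proof}

\section{Proof of Theorems \ref{T:1.1}--\ref{T:1.3}}\label{S:3}

We shall use Proposition~\ref{P:4.1} with $K=K_0$. Its proof does not depend on this section.

\subsection{Absence of deterministic slow vectors}

Let $a<b$ be gap indices, and let $\bH$ be as in case (i) of Section~\ref{S:2.2}. We say that $\Theta\in\bH$ is {\it slow at time $s$} if
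$$
\limsup_{t\to\infty}\frac1t\log\|\bS_{s,t}\Theta\|<\Lambda .
$$
This is a Borel property of $\Theta$ and of the path after time $s$.

\begin{proposition}\label{P:3.1}
Let $w_0\in H$ and $\Theta\in\bH$. If $\Theta$ is slow at time $0$ with positive $\pP_{w_0}$-probability, then it is orthogonal to all flag tensors.
\end{proposition}

\begin{proof}
{\it Step 1: The slow vectors form a hyperplane.}
Let $w$ be the solution issued from $w_0$. We take a stationary solution on $(-\infty,0]$, independent of $w$, and continue it to positive times by Proposition~\ref{P:4.1}(a). This gives a two-sided path $\tilde\om$ which is $K_0$-close to $w$ and whose law is absolutely continuous with respect to $\pP$. Hence $\tilde\om$ has an Oseledets splitting, and a principal adjoint solution $\tilde\by(t)$ consisting of flag tensors.

We apply Lemma~\ref{L:2.1}, with $\tilde\om$ as the reference path and $w$ as its perturbation, and set $\by(s)=\HH_s^*\tilde\by(s)$. By \eqref{E:2.8}, $\by$ is an adjoint solution for $w$ and consists of flag tensors. The first inequality in \eqref{E:2.7} shows that
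\begin{equation}\label{E:3.1}
\|\by(t)\|=e^{(-\Lambda+o(1))t}.
\end{equation}
Since $S_{s,t}^*$ is injective, $\by(s)\ne0$ for all $s\ge0$.

If $\lag\Psi,\by(s)\rag=0$, then $\HH_s\Psi=0$, and by \eqref{E:2.7} the growth rate of $\bS_{s,t}\Psi$ is at most $\Lambda'$. Conversely, $\lag\bS_{s,t}\Psi,\by(t)\rag$ does not depend on $t$, and by \eqref{E:3.1} it tends to zero if $\Psi$ is slow. Thus, almost surely, for all $s\ge0$ and $\Psi\in\bH$,
\begin{equation}\label{E:3.2}
\text{$\Psi$ is slow at time $s$}\quad\Longleftrightarrow\quad\lag\Psi,\by(s)\rag=0 .
\end{equation}

\smallskip
{\it Step 2: Differentiation.}
Let $\EE$ be the set of paths for which $\Theta$ is slow at time~$0$. We claim that, almost surely on $\EE$,
\begin{equation}\label{E:3.3}
\lag\bL_{f_i}\bS_{0,t}\Theta,\by(t)\rag=0\quad\text{for all $i\ge1$ and almost every $t>0$}.
\end{equation}
Let $\varphi=\chi(t)f_i$ with $\chi\in C_0^\infty(0,\infty)$. For large $N$, let $w^\es$ be the process in Proposition~\ref{P:4.1}(b). By \eqref{E:4.2} and the Borel--Cantelli lemma, there is a sequence $\es_j\to0$ such that, almost surely on $\{w\in\EE\}$, we have $w^{\es_j}\in\EE$ for all large $j$. For these $j$, relations \eqref{E:3.1} and \eqref{E:3.2} give
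$$
\lim_{t\to\infty}\lag\bS^{w^{\es_j}}_{0,t}\Theta,\by(t)\rag=0,\qquad\lag\Theta,\by(0)\rag=0 .
$$
Inequality \eqref{E:4.3} now implies that
$$
\Bigl|\int_0^\infty\chi(t)\lag\bL_{f_i}\bS_{0,t}\Theta,\by(t)\rag\dd t\Bigr|\le\frac CN,
$$
where $C$ does not depend on $N$. Letting $N\to\infty$, and then letting $\chi$ run over a countable dense family, we obtain \eqref{E:3.3}.

\smallskip
{\it Step 3: Bootstrap.}
Fix a non-random $v\in C([0,1];\PN_RH)$, and let $\Theta^{(j)}$ be the adapted processes defined by \eqref{E:2.5}. Let us show by induction that, almost surely on $\EE$,
\begin{equation}\label{E:3.4}
\lag\Theta^{(j)}(t),\by(t)\rag=0\quad\text{for all $t\in[0,1]$}.
\end{equation}
For $j=0$, this is \eqref{E:3.2}. Assume it holds for some $j$. Then, for each rational $s\in[0,1)$, the $\FF_s$-measurable tensor $\Theta^{(j)}(s)$ is slow at time $s$ on $\EE$. Step~2 is valid for any initial point and any tensor. So the Markov property gives, almost surely on $\EE$,
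$$
\lag\bS_{s,t}\Theta^{(j)}(s),\bL_{f_i}^*\by(t)\rag=0\quad\text{for all $i$ and almost every $t>s$}.
$$
Here we used that $\by(t)\in\bH^1$ for almost every $t$. As $s\uparrow t$, we have $\bS_{s,t}\Theta^{(j)}(s)\to\Theta^{(j)}(t)$ in $\bH$. Hence $\lag\bL_{v(t)}\Theta^{(j)}(t),\by(t)\rag=0$ for almost every $t$, and
$$
\lag\Theta^{(j+1)}(t),\by(t)\rag=\int_0^t\lag\bL_{v(s)}\Theta^{(j)}(s),\by(s)\rag\dd s=0 .
$$
This proves \eqref{E:3.4}.

Summing the Taylor series, we get $\lag\bS^{w+v}_{0,1}\Theta,\by(1)\rag=0$ almost surely on $\EE$. As $\EE$ has positive probability, there is a realisation for which this holds for all $v$ in a countable dense subset of $C([0,1];H)$. By \eqref{E:2.4}, it then holds for all $v$. This is \eqref{E:2.10} with $\by=\by(1)$, and Theorem~\ref{T:2.2} completes the proof.
\end{proof}

\subsection{Simplicity of the exponents}

Here we prove Theorem~\ref{T:1.1}. We use the following theorem of Ledrappier \cite{Le}, in the form recalled in \cite{AV}.

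\medskip\noindent
{\bf Invariance principle.} {\sl Let $T$ be an invertible measure-preserving map of a Lebesgue space, and let $B$ be a function with values in $GL_m(\R)$ such that $\log\|B^{\pm1}\|$ are integrable. Let $\mathcal B$ be a sub-$\sigma$-algebra whose iterates generate the whole $\sigma$-algebra, such that $T^{-1}\mathcal B\subset\mathcal B$ and $B$ is $\mathcal B$-measurable. If all the Lyapunov exponents of $B$ coincide, then any measurable family $\rho(\om)$ of probability measures on the projective space satisfying $B(\om)_*\rho(\om)=\rho(T\om)$ is $\mathcal B$-measurable, up to a null set.}

\medskip
Suppose that some finite exponent is multiple. Then there are gap indices $a<b$ with $m=b-a\ge2$ and $\la_{a+1}=\dots=\la_b$. Let $\bH=\Ext^{a+1}H$, as in case (ii) of Section~\ref{S:2.2}, and write $\bF(\om)=\bF(0)$. We choose a version of this space that depends only on the past of $\om$.

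\smallskip
{\it Step 1: An invariant family of measures.}
A Euclidean norm on $\bF$ determines a rotation-invariant probability measure on the projective space of~$\bF$. Let $\sigma_k(\om)$ be the measure determined by the norm $\Theta\mapsto\|\bS_{0,k}\Theta\|$, and let $\rho_j=j^{-1}\sum_{k=1}^j\sigma_k$.

Using an $\FF_0$-measurable orthonormal frame, we identify $\bF$ with $\R^m$. The restriction of $\bS_{0,1}$ to $\bF$ becomes a matrix $A(\om)$, and
$$
A(\om)_*\sigma_{k+1}(\om)=\sigma_k(\vartheta_1\om).
$$
Testing against a countable dense family of continuous functions, we may regard $\{\rho_j\}$ as a bounded sequence in $L^2(\Omega;\ell^2)$. By weak compactness and Mazur's lemma, there are non-random convex combinations $\tilde\rho_i$ of $\{\rho_j:j\ge i\}$ that converge weakly, almost surely, to a random probability measure $\rho$. The limit satisfies $A(\om)_*\rho(\om)=\rho(\vartheta_1\om)$.

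The function $\log^+\|A\|$ is integrable by \eqref{E:2.2}. The Birkhoff averages of $\log|\det A|$ converge to the finite number $m\Lambda$, so this function is integrable too. Hence so are $\log\|A^{\pm1}\|$. We apply the invariance principle with
$$
T=\vartheta_{-1},\qquad B(\om)=A(\vartheta_{-1}\om)^{-1},\qquad\mathcal B=\FF_0 .
$$
It shows that $\rho$ has a version depending only on the past.

Let $G(\om)\subset GL(\bF)$ be the stabiliser of $\rho(\om)$. It is a closed subgroup, and we denote its Lie algebra by $\mathfrak s(\om)$. As $m\ge2$, the group $SL_m(\R)$ preserves no probability measure on the projective space. Therefore
\begin{equation}\label{E:3.5}
\mathfrak s(\om)\ne\mathfrak{gl}(\bF).
\end{equation}

\smallskip
{\it Step 2: Modifications of the future preserve $\rho$.}
Let $\varphi=\chi(t)f_i$ as before. Let $\om^\es$ be the path that agrees with $\om$ for $t\le0$ and with the process $w^\es$ of Proposition~\ref{P:4.1}(b) for $t\ge0$. Its law is absolutely continuous with respect to $\pP$, so $\tilde\rho_j(\om^\es)\to\rho(\om^\es)$ almost surely. Moreover, $\bF(\om^\es)=\bF(\om)$ and $\rho(\om^\es)=\rho(\om)$, since the two paths have the same past.

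We apply Lemma~\ref{L:2.1} with reference path $\om$ and perturbation $\om^\es$. Let $\HH^\es$ be the restriction of $\HH_0$ to $\bF$. Take a basis $\theta_1,\dots,\theta_b$ of $F_b$, depending only on the past, whose first $a$ elements span $F_a$. For $a<p\le b$, put
$$
\theta_p(t)=S_t\theta_p,\qquad\Theta_p(t)=S_t\theta_1\wedge\dots\wedge S_t\theta_a\wedge\theta_p(t).
$$
Let $\Xi_q(t)$, $a<q\le b$, be the principal adjoint solutions with $\lag\Theta_p(t),\Xi_q(t)\rag=\delta_{pq}$. We represent an operator $X$ in $\bF$ by the matrix $\lag X\Theta_p(0),\Xi_q(0)\rag$. Then \eqref{E:2.8} and \eqref{E:4.3} give
\begin{equation}\label{E:3.6}
\limsup_{\es\to0}\Bigl\|\frac{\HH^\es-I}{\es}-D\Bigr\|\le\frac CN,\qquad D_{pq}=\int_0^\infty\chi(t)\lag\bL_{f_i}\Theta_p(t),\Xi_q(t)\rag\dd t .
\end{equation}

Let $\es$ run over a fixed sequence tending to zero. By \eqref{E:3.6}, $\HH^\es$ is eventually invertible. When it is, \eqref{E:2.6} and \eqref{E:2.7} imply that
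$$
\frac{\|\bS^{w^\es}_{0,k}\Theta\|}{\|\bS_{0,k}\HH^\es\Theta\|}\to1\quad\text{as $k\to\infty$, uniformly in $\Theta\in\bF\setminus\{0\}$}.
$$
If the ratio of two Euclidean norms tends to $1$ uniformly, then the total variation distance between the associated measures tends to zero. Thus $\HH^\es_*\sigma_k(\om^\es)-\sigma_k(\om)\to0$. Passing to the convex combinations, we obtain $\HH^\es_*\rho(\om^\es)=\rho(\om)$, that is, $\HH^\es\in G(\om)$.

Any limit point $X$ of $\es^{-1}(\HH^\es-I)$ belongs to $\mathfrak s(\om)$, because $(\HH^\es)^{\lfloor t/\es\rfloor}\to e^{tX}$ along the corresponding subsequence. So $D$ is within distance $C/N$ of $\mathfrak s(\om)$. Since $D$ and $C$ do not depend on $N$, we conclude that $D\in\mathfrak s(\om)$ almost surely.

\smallskip
{\it Step 3: An algebraic relation.}
Let us condition on the past. By \eqref{E:3.5}, there is a non-zero matrix $(c_{pq})$, now non-random, that annihilates $\mathfrak s$. We let $\chi$ run over a countable dense family and use Fubini's theorem. This gives a time $t>0$ at which, almost surely, the vectors $S_t\theta_j$ belong to $H^1$ and
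\begin{equation}\label{E:3.7}
\sum_{p,q}c_{pq}\lag\bL_{f_i}\Theta_p(t),\Xi_q(t)\rag=0\quad\text{for all $i\ge1$}.
\end{equation}
From now on, we write $\theta_j$ and $\Theta_p$ for $S_t\theta_j$ and $\Theta_p(t)$.

Let $\by_a$ and $\by_b$ span $\Ext^aY_a$ and $\Ext^bY_b$ at time $t$, normalised by
$$
\lag\theta_1\wedge\dots\wedge\theta_a,\by_a\rag=\lag\theta_1\wedge\dots\wedge\theta_b,\by_b\rag=1 .
$$
By Cramer's rule, $\Xi_q(t)=\by_a\wedge\hat y_q$, where $\hat y_q$ is defined by
$$
\lag\psi,\hat y_q\rag=\lag\theta_1\wedge\dots\wedge\theta_{q-1}\wedge\psi\wedge\theta_{q+1}\wedge\dots\wedge\theta_b,\by_b\rag,\qquad\psi\in H .
$$
Thus the left-hand side of \eqref{E:3.7} is a bilinear form in $(\by_a,\by_b)$. It has finite rank, since it involves only the vectors $\theta_j$ and $L_{f_i}\theta_j$. We can therefore write it as $\lag\Psi_i,\by_a\otimes\by_b\rag$, with an $\FF_t$-measurable tensor $\Psi_i\in\Ext^aH\otimes\Ext^bH$.

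Relation \eqref{E:3.7} says that $\Psi_i$ is almost surely slow at time $t$. By the Markov property and Proposition~\ref{P:3.1}, $\Psi_i$ is almost surely orthogonal to {\it all\/} flag tensors.

\smallskip
{\it Step 4: Contradiction.}
Let $F$ be the span of $\theta_1,\dots,\theta_b$, and let $\theta_1^*,\dots,\theta_b^*$ be the dual basis in $F$. Given $z_{a+1},\dots,z_b\in F^\perp$, we test $\Psi_i$ against the flag tensor built from
$$
y_j=\theta_j^*\quad(j\le a),\qquad y_q=\theta_q^*+z_q\quad(a<q\le b).
$$
For this tensor, $\hat y_q=y_q$. Subtracting the relation with all $z_q=0$, we get
$$
0=\sum_{p,q}c_{pq}\lag\bL_{f_i}\Theta_p,\theta_1^*\wedge\dots\wedge\theta_a^*\wedge z_q\rag=\sum_{p,q}c_{pq}\lag L_{f_i}\theta_p,z_q\rag .
$$
The second equality holds because $\theta_p$ is orthogonal to $\theta_1^*,\dots,\theta_a^*$ and $z_q$, so the terms in which $L_{f_i}$ acts on another factor vanish.

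Choose $q$ such that $\theta=\sum_pc_{pq}\theta_p$ is non-zero. As $z_q\in F^\perp$ is arbitrary, we have $L_{f_i}\theta\in F$ for all $i$. This contradicts Lemma~\ref{L:2.3} and proves Theorem~\ref{T:1.1}.\qed

\subsection{Unique ergodicity}

Let us prove Theorem~\ref{T:1.2}. By Theorem~\ref{T:1.1}, $r$ is a gap index. We use Proposition~\ref{P:3.1} with $a=0$ and $b=r$. Then $\bH=\Ext^rH$ and $\Lambda=\la_1+\dots+\la_r$, and the next exponent is $\Lambda+\la_{r+1}-\la_r$.

The tensor $\Theta=\theta_1\wedge\dots\wedge\theta_r$ is itself a non-zero flag tensor, so it is almost surely not slow. In the notation of Step~1 of the proof of that proposition, this means that $\HH_0\Theta\ne0$. By \eqref{E:2.7},
$$
\|\bS^w_{0,t}\Theta-\bS^{\tilde\om}_{0,t}\HH_0\Theta\|\le Ce^{(\Lambda'+\delta)t}.
$$
The vector $\bS^{\tilde\om}_{0,t}\HH_0\Theta$ spans $\Ext^rF_r(\vartheta_t\tilde\om)$, and its norm is $e^{(\Lambda+o(1))t}$. This proves the first assertion and shows that
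\begin{equation}\label{E:3.8}
\limsup_{t\to\infty}\frac1t\log d\bigl(S_t\VV,F_r(\vartheta_t\tilde\om)\bigr)\le\Lambda'-\Lambda .
\end{equation}
The same path $\tilde\om$ serves for $\VV'$. Since $\Lambda'$ is any real number in $[\Lambda+\la_{r+1}-\la_r,\Lambda)$, the second assertion follows.

Let $\mu_r$ be the law of $\xi(\om)=(\om(0),F_r(\om))$ under $\pP$. As $F_r$ is invariant and $\FF_0$-measurable, $\mu_r$ is a stationary measure. Let $\varrho$ be the density of the law of $\tilde\om$ with respect to $\pP$, and let $f$ be a bounded Lipschitz function on $H\times\Gr_r$. By \eqref{E:3.8}, the closeness of $w$ and $\tilde\om$, and the mixing of $\vartheta_t$,
$$
\E f(w(t),S_t\VV)=\int_\Omega f(\xi(\vartheta_t\om))\,\varrho(\om)\dd\pP+o(1)\to\int f\dd\mu_r .
$$
This holds for every initial point, so $\mu_r$ is the only stationary measure.\qed

\subsection{Finiteness of the exponents}

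It remains to prove Theorem~\ref{T:1.3}. Let $\iota=0$, so that $L_w$ is skew-symmetric. It suffices to treat $r=\dim\PN_RH$ for each $R\ge1$. On $\bH=\Ext^rH$, the lowest eigenvalue $\gamma$ of $-\bD$ is then simple, and the next one is at least $\gamma+1$. Let $\Phi$ be the corresponding unit eigenvector.

\smallskip
{\it Step 1: Subharmonicity.}
Equation \eqref{E:0.2} is well posed for complex $\kappa$ with $\operatorname{Re}\kappa>0$. The operator $\bS_{0,j}$ depends holomorphically on $\kappa$, and the energy identity gives $\|\bS_{0,j}\|\le e^{-\gamma j\operatorname{Re}\kappa}$. Hence
$$
\Lambda_j(\kappa)=j^{-1}\,\E\log\|\bS_{0,j}\|
$$
is either subharmonic or identically $-\infty$. By subadditivity, $\Lambda_{2^i}$ decreases to a function $\Lambda(\kappa)$ with the same property. For real $\kappa$, it is equal to $\la_1+\dots+\la_r$.

If $\Lambda\not\equiv-\infty$, then the set $\{\Lambda=-\infty\}$ is polar and has Hausdorff dimension zero (see Chapter~3 of \cite{Ra}). So it is enough to show that $\Lambda\not\equiv-\infty$.

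\smallskip
{\it Step 2: Large diffusivity.}
Write
$$
e^{\kappa\gamma t}\bS_{0,t}\Phi=g(t,\kappa)\Phi+\Xi(t),\qquad\Xi(t)\perp\Phi .
$$
The function $g$ is holomorphic in $\kappa$, and $|g|\le1$. For real $\kappa$, skew-symmetry gives
$$
\p_tg=-\lag\Xi,\bL_w\Phi\rag,\qquad\tfrac12\p_t\|\Xi\|^2+\kappa\|\Xi\|^2\le\|\bL_w\Phi\|\,\|\Xi\| .
$$
The second relation implies that $\kappa^2\int_0^j\|\Xi\|^2\dd t\le D_j$, where $D_j=\int_0^j\|\bL_w\Phi\|^2\dd t$. The first then yields $|1-g(j,\kappa)|\le D_j/\kappa$. Note that $\E D_j\le Cj$, because $\|\bL_w\Phi\|\le C\|w\|$.

\smallskip
{\it Step 3: Conclusion.}
The function $U(\kappa)=-\log|g(j,\kappa)|$ is non-negative and superharmonic, and $U(2D_j+2)\le\log2$. In the half-plane $\operatorname{Re}\kappa>1$, it dominates the Poisson integral of its boundary values. Evaluating at $\kappa=2D_j+2$, we get
$$
\int_{-1}^1U(1+is)\dd s\le2\pi(2D_j+1)\log2 .
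$$
Since $\log\|\bS_{0,j}\|\ge-\gamma j\operatorname{Re}\kappa-U(\kappa)$, the integrals $\int_{-1}^1\Lambda_j(1+is)\dd s$ are bounded below uniformly in $j$. By monotone convergence, $\Lambda\not\equiv-\infty$.\qed

\section{Refined uniform Feller property}\label{S:4}

The following proposition plays the role of \cite[Proposition~4.1]{MN}. As there, the squeezing rate $K$ is arbitrary, and the error is made small by increasing the number of controlled modes. We denote by $w$ the solution of \eqref{E:0.1} issued from $w_0\in H$, and by $\PN$ the underlying probability.

\begin{proposition}\label{P:4.1}
Under Condition {\rm(A)}, the following assertions hold for any $K\ge1$.
\begin{itemize}
\item[\bf(a)] For any $w_0'\in H$, there is an adapted process $w'$, depending measurably on $w_0'$, that is almost surely $K$-close to $w$ and whose law is absolutely continuous with respect to $\pP_{w_0'}$.

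\item[\bf(b)] Let $\varphi=\chi(t)f_i$ with $\chi\in C_0^\infty(0,\infty)$. For any sufficiently large $N$, there are adapted processes $w^\es$, $0<\es\le1$, whose laws are absolutely continuous with respect to $\pP_{w_0}$, such that
\begin{equation}\label{E:4.1}
\|w^\es(t)-w(t)-\es\varphi(t)\|\le C\es N^{-1}e^{-Kt},\quad t\ge0 .
\end{equation}
The random constant $C$ does not depend on $\es$ or $N$. Moreover, for any Borel set $\EE\subset C(\R_+;H)$,
\begin{equation}\label{E:4.2}
\PN\{w\in\EE,\ w^\es\notin\EE\}\to0\quad\text{as $\es\to0$}.
\end{equation}

\item[\bf(c)] Almost surely, the following is true. Let $\Theta\in\bH$, and let $\Xi$ be an adjoint solution for $w$ with $\|\Xi(t)\|=O(e^{(K-2M-1)t})$. Then the limit $J^\es=\lim_{t\to\infty}\lag\bS^{w^\es}_{0,t}\Theta,\Xi(t)\rag$ exists, and
\begin{equation}\label{E:4.3}
\limsup_{\es\to0}\Bigl|\frac{J^\es-\lag\Theta,\Xi(0)\rag}{\es}-\int_0^\infty\lag\bL_{\varphi(t)}\bS_{0,t}\Theta,\Xi(t)\rag\dd t\Bigr|\le\frac CN,
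\end{equation}
where $C$ does not depend on $N$.
\end{itemize}
\end{proposition}

\begin{proof}
{\it Step 1: Construction.}
Let $B(w)=-\KK w\cdot\nabla w$. Take $\zeta_0\in\QN_NH$ and a function $\psi\in C^1(\R_+;\PN_NH)$ vanishing for $t\ge T$. We set $w'=w+\psi+\zeta$, where $\zeta(t)\in\QN_NH$ solves
\begin{equation}\label{E:4.4}
\p_t\zeta=\nu\Delta\zeta+\QN_N\bigl(B(w+\psi+\zeta)-B(w)\bigr),\qquad\zeta(0)=\zeta_0 .
\end{equation}
For each path $w$, this problem is globally well posed, by the same arguments as for the deterministic Navier--Stokes system and the estimate below. The solution is adapted.

For (a), we take $\psi(t)=((1-t)_+)^2\,\PN_N(w_0'-w_0)$ and $\zeta_0=\QN_N(w_0'-w_0)$. For (b), we take $\psi=\es\varphi$ and $\zeta_0=0$, and write $w^\es$ for $w'$.

\smallskip
{\it Step 2: Squeezing.}
Let $|\psi|=\|\nabla\psi\|_{L^\infty}$. Since $\lag\KK w'\cdot\nabla\zeta,\zeta\rag=0$, we have
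\begin{align*}
\tfrac12\p_t\|\zeta\|^2+\nu\|\zeta\|_1^2&=-\lag\KK w'\cdot\nabla\psi,\zeta\rag-\lag\KK(\psi+\zeta)\cdot\nabla w,\zeta\rag\\
&\le C|\psi|\bigl(\|w\|+|\psi|+\|\zeta\|\bigr)\|\zeta\|+C\|w\|\bigl(|\psi|+\|\zeta\|_{1/2}\bigr)\|\zeta\|_1 .
\end{align*}
Interpolation, Young's inequality, and the bound $\|\zeta\|_1\ge N\|\zeta\|$ give
$$
\p_t\|\zeta\|^2+\nu N^2\|\zeta\|^2\le C\bigl(1+\|w\|^4+|\psi|\bigr)\|\zeta\|^2+C|\psi|^2\bigl(1+\|w\|^2+|\psi|^2\bigr).
$$
By \eqref{E:1.1} and the Gronwall lemma,
$$
\|\zeta(t)\|^2\le Ce^{M_1t}\Bigl(e^{-\nu N^2t}\|\zeta_0\|^2+N^{-2}e^{-\nu N^2(t-T)_+}\sup_{[0,T]}|\psi|^2\Bigr).
$$
Here $M_1$ is non-random and does not depend on $N$ or $\psi$. The constant $C$ depends only on the path $w$, on $T$, and on an upper bound for $|\psi|$. If $\nu N^2\ge M_1+2K$, we obtain the $K$-closeness in (a) and inequality \eqref{E:4.1}.

\smallskip
{\it Step 3: Change of measure.}
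By \eqref{E:4.4}, the process $w'$ solves \eqref{E:0.1} with the additional force
$$
\p_t\psi-\nu\Delta\psi-\PN_N\bigl(B(w')-B(w)\bigr)\in\PN_NH .
$$
As no $b_j$ vanishes, this force can be written as a finite sum $\sum_jb_jh_j(t)f_j$ with adapted coefficients. We have
$$
\|\PN_N(B(w')-B(w))\|\le C_N(\|w\|+\|w'\|)\|w'-w\| .
$$
So Step~2 and \eqref{E:1.1} show that $\mathcal I=\int_0^\infty\sum_jh_j^2\dd t$ is almost surely finite. In case (b), $\mathcal I=O(\es^2)$ almost surely for fixed $N$.

Given $R>0$, let us switch off the additional force when $\int_0^t\sum_jh_j^2\dd s$ reaches $R$. By Girsanov's theorem and uniqueness in law for \eqref{E:0.1}, the law of the resulting process is equivalent to $\pP_{w'(0)}$. By Pinsker's inequality, the total variation distance between these two laws is at most $\sqrt R$. This process coincides with $w'$ on $\{\mathcal I<R\}$.

Letting $R\to\infty$, we obtain the absolute continuity in (a) and (b). In case (b), letting first $\es\to0$ and then $R\to0$, we see that the law of $w^\es$ converges to $\pP_{w_0}$ in total variation.

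\smallskip
{\it Step 4: Proof of \eqref{E:4.2}.}
Given $\delta>0$, choose a continuous function $f:C(\R_+;H)\to[0,1]$ such that $\E|\mathbf 1_\EE(w)-f(w)|\le\delta$. By Step~3, $\E|\mathbf 1_\EE(w^\es)-f(w^\es)|\le2\delta$ for small $\es$. By \eqref{E:4.1}, $f(w^\es)\to f(w)$ almost surely. Hence the upper limit of $\E|\mathbf 1_\EE(w^\es)-\mathbf 1_\EE(w)|$ is at most $3\delta$, which proves \eqref{E:4.2}.

\smallskip
{\it Step 5: Proof of \eqref{E:4.3}.}
Let $\Theta^\es(t)=\bS^{w^\es}_{0,t}\Theta$. By \eqref{E:2.3},
$$
\lag\Theta^\es(t),\Xi(t)\rag-\lag\Theta,\Xi(0)\rag=\es\int_0^t\lag\bL_\varphi\Theta^\es,\Xi\rag\dd s+\int_0^t\lag\bL_\zeta\Theta^\es,\Xi\rag\dd s .
$$
In view of \eqref{E:4.1}, estimate \eqref{E:2.2} holds for $\Theta^\es$ uniformly in $\es$ and $N$. Combining it with \eqref{E:2.1} and \eqref{E:4.1}, we get
$$
\int_{k-1}^k|\lag\bL_\zeta\Theta^\es,\Xi\rag|\dd s\le\frac{C\es}N\,e^{-Kk}\,e^{Mk}\|\Theta\|\,e^{Mk}\|\Xi(k)\|\le\frac{C\es}N\,e^{-k}.
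$$
Thus $J^\es$ exists, and the second integral contributes at most $C\es/N$. In the first one, $\varphi$ has compact support in time and $\bL_\varphi^*\Xi\in L^2(0,T;\bH)$. By \eqref{E:2.4}, $\Theta^\es(t)\to\bS_{0,t}\Theta$ uniformly on $[0,T]$ as $\es\to0$. This gives \eqref{E:4.3}.
\end{proof}

\section{Applications}\label{S:5}

In this section, we assume that Condition (A) holds and $\la_1>-\infty$.

\subsection{The strange eigenmode}

Up to a random factor and an exponentially smaller error, all solutions of \eqref{E:0.2} are the same.

\begin{proposition}
Let $w_0\in H$ and $\theta_0,\theta_0'\in H\setminus\{0\}$. Then, $\pP_{w_0}$-almost surely, there is a number $c\ne0$ such that
$$
\limsup_{t\to\infty}\frac1t\log\|S_t\theta_0-c\,S_t\theta_0'\|\le\la_2<\la_1=\lim_{t\to\infty}\frac1t\log\|S_t\theta_0\| .
$$
\end{proposition}

\begin{proof}
We use Proposition~\ref{P:3.1} with $a=0$ and $b=1$. Together with \eqref{E:3.2}, it shows that $c=\lag\theta_0,\by(0)\rag/\lag\theta_0',\by(0)\rag$ is well defined and non-zero. The vector $\theta_0-c\theta_0'$ is slow. By Step~1 of the proof of that proposition, its growth rate is at most $\Lambda'$ for every real $\Lambda'\in[\la_2,\la_1)$. The remaining relations follow from Theorems~\ref{T:1.1} and~\ref{T:1.2}.
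\end{proof}

\subsection{The Furstenberg--Khasminskii formula}

Let us represent a line in $H$ by a unit vector $\theta$, defined up to sign.

\begin{proposition}
The function $\|\theta\|_1^2$ is $\mu_1$-integrable, and
$$
\la_1=\int\bigl(\lag L_w\theta,\theta\rag-\kappa\|\theta\|_1^2\bigr)\dd\mu_1 .
$$
If $\iota=0$, then, for any $w_0\in H$ and $\theta_0\ne0$, the solution of \eqref{E:0.2} satisfies
$$
\lim_{t\to\infty}\frac1t\int_0^t\frac{\|\nabla\theta(s)\|^2}{\|\theta(s)\|^2}\dd s=-\frac{\la_1}{\kappa}\qquad\text{$\pP_{w_0}$-almost surely}.
$$
\end{proposition}

\begin{proof}
Let $Q(w,\theta)$ be the integrand in the first formula, with $Q=-\infty$ if $\theta\notin H^1$. The energy identity reads $\p_t\log\|\theta(t)\|=Q(w(t),\theta(t)/\|\theta(t)\|)$. By \eqref{E:2.1},
$$
Q\le C\|w\|^4-\tfrac\kappa2\|\theta\|_1^2,
$$
so the positive part of $Q$ is $\mu_1$-integrable. Birkhoff's theorem, applied to a non-zero solution in $F_1$, gives $\int Q\dd\mu_1=\la_1$. As $\la_1$ is finite, $\|\theta\|_1^2$ is integrable. For $\iota=0$, we have $Q=-\kappa\|\theta\|_1^2$, and the last assertion follows from the energy identity and Theorem~\ref{T:1.2}.
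\end{proof}

Thus the length scale $(\kappa/|\la_1|)^{1/2}$ selected by a freely decaying scalar does not depend on the initial state of the scalar or of the fluid.

\end{document}
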